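\documentclass{amsart}

\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb, hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}

\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hu}{\widehat{u}}

\begin{document}

\title[Multi-layer deformed polynuclear growth]{Limit shape and Gaussian fluctuations of multi-layer deformed polynuclear growth}
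\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The multi-layer $t$-PNG model is an ensemble of interacting lines whose top line describes the $t$-deformed polynuclear growth. For every fixed $t \in [0,1)$ we find the limit shape of the whole ensemble, and we prove that its fluctuations converge to an inhomogeneous Gaussian free field. The stiffness of this field varies from point to point and is given by the dressed charge of a Bethe integral equation. For $t=0$ these statements reduce to the theorems of Vershik--Kerov, Logan--Shepp, and Kerov on the Plancherel measure.

Both results hold for the Macdonald analogue of the model, with arbitrary fixed $q, t \in [0,1)$. We also obtain the limit shape of Macdonald measures with two equal specializations, including the slices of Macdonald plane partitions. The proofs use no determinantal structure. They treat the measure as the ground state of a Hamiltonian that is local in the columns of the Young diagram.
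\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{Intro}

\emph{Polynuclear growth} (PNG) describes a one-dimensional interface on which islands of unit height nucleate at random, spread sideways, and merge. Aggarwal--Borodin--Wheeler \cite{ABW} deformed it by a parameter $t \in [0,1)$: in their $t$-PNG model, each merger creates a new island with probability $t$. They showed that the height of the droplet at one point is distributed as the first column of a partition sampled from a Hall--Littlewood measure, and that it has Tracy--Widom fluctuations. One of the directions they left open is a version with many layers, in which the other columns appear as well. For $t=0$ this is the multi-layer PNG of Pr\"ahofer--Spohn \cite{PS}.

At a given time $T>0$, the multi-layer model is easy to describe. Consider integer-valued step functions $h_1 \ge h_2 \ge \cdots \ge 0$ on $[-T,T]$ that vanish at $\pm T$ and make finitely many jumps in total, each of size $\pm 1$. Give the jump locations Lebesgue measure, multiply by $1-t^d$ whenever a gap $h_j - h_{j+1}$ drops from $d$ to $d-1$, and normalize. For each $z$, the numbers $h_j(z)$ are then the column lengths of a Hall--Littlewood partition. By Theorem 5.1 of \cite{ABW}, $h_1(z)$ has the law of the height at $(T+z, T-z)$ in the $t$-PNG model with intensity $1-t$. Of order $T$ lines are nontrivial, and together they form a random surface. This text is about the bulk of that surface.

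For $t=0$ the lines are free fermions, and the bulk is well understood. The limit shape is the curve of Vershik--Kerov \cite{VK} and Logan--Shepp \cite{LS}, and the fluctuations are given by Kerov's central limit theorem \cite{Kerov, IO}. In space-time, such models converge to the Gaussian free field; see Borodin--Ferrari \cite{BF}. Similar theorems are known for Jack measures \cite{DF, Moll}, and for the Macdonald processes of Borodin--Corwin \cite{BC} when their parameters tend to $1$ \cite{Ahn, BCF, BG}.

For fixed $t>0$, or more generally for fixed Macdonald parameters $q \ne t$, much is known about the edge; see \cite{ABW, ACH, Borodin, BC, CMR, Dimitrov, DL}. The Macdonald difference operators give observables such as $\sum_i q^{\lambda_i} t^{-i}$, and at fixed $(q,t)$ these only see the ends of the diagram. As far as we know, neither the limit shape nor the fluctuations in the bulk had been found.

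There is a prediction for what should happen. Brun--Dubail \cite{BD} and Granet--Budzik--Dubail--Jacobsen \cite{GBDJ} argued that an interacting model with a curved limit shape should fluctuate as an \emph{inhomogeneous} Gaussian free field, whose stiffness depends on the local slope and is determined by the Bethe ansatz. Rigorous results for interacting lattice models include limit shapes of the five-vertex model \cite{GKW}, and convergence to the ordinary free field in translation-invariant states of weakly interacting dimers \cite{GMT} and of the six-vertex model \cite{DKLM}. We are not aware of an earlier proof of the inhomogeneous prediction in such a model.

We prove two limit theorems for the multi-layer $t$-PNG model. Let $T \to \infty$ with $z/T \in (-1,1)$ fixed, and put $\gamma = (T^2 - z^2)^{1/2}$. The first, a case of Theorem \ref{shape} below, says that for each $x>0$,
\[
\gamma^{-1} h_{\lfloor \gamma x \rfloor + 1}(z) \longrightarrow \Omega(x) = \int_{-\pi}^{\pi} u_x(\theta) \frac{d\theta}{2\pi}
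\]
in probability, where $u_x$ is the unique even solution of
\[
u(\theta) = \max \bigg\{ 0, \; 2(1-t)\cos\theta - x + \int_{-\pi}^{\pi} \frac{1-t^2}{|1 - t e^{\mathrm{i}(\theta - \theta')}|^2} \, u(\theta') \frac{d\theta'}{2\pi} \bigg\}.
\]
The function $u_x$ vanishes for $x \ge 2(1-t)$. For smaller $x$, it is supported on an arc $[-\alpha(x), \alpha(x)]$.

The second is Theorem \ref{field} below. It says that, as a generalized function of $j$ and jointly at finitely many values of $z$,
\[
h_j(z) - \mathbb{E} h_j(z) \longrightarrow \Phi \big( \alpha(j/\gamma), \artanh(z/T) \big).
\]
Here $\Phi$ is the Gaussian field on the strip $(0,\pi) \times \mathbb{R}$ with action
\[
\frac{\pi}{2} \iint Z(\alpha)^{-2} \, |\nabla \Phi(\alpha, s)|^2 \, d\alpha \, ds,
\]
and $Z(\alpha)$ is the boundary value of the solution to a linear integral equation on $[-\alpha, \alpha]$. That equation is the one for the density of Bethe roots in the ground state of the $q$-boson model \cite{BIK}, where $Z$ is called the dressed charge. For $t=0$, the ratio $\Phi/Z$ is the ordinary Gaussian free field. For $t>0$ it is not (Remark \ref{notGFF}).

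Nothing in the argument is special to Hall--Littlewood functions, so we work with all fixed $q,t \in [0,1)$. Theorem \ref{shape} gives the limit shape of Macdonald measures with two equal specializations, provided the rescaled power sums converge in $\ell^2$. This covers all diagonal slices of the Macdonald plane partitions of Vuleti\'c \cite{Vuletic}. Theorem \ref{clt} gives Gaussian fluctuations when finitely many power sums are nonzero. We do not treat two unrelated specializations, nor local statistics in the bulk.

The proofs start from the fact that such a measure is the squared modulus of a coherent state in the Fock space of symmetric functions. This state is the ground state of an explicit Hamiltonian with spectrum $\{0,1,2,\ldots\}$. For free fermions this point of view appears in \cite{PS, BO, BBW}, and coherent states were used for Jack measures by Moll \cite{Moll}. The new ingredient is that, at fixed $(q,t)$, multiplication by a power sum is local in the columns of the diagram. The diagram can therefore be cut after any column at a small cost in energy. The part to the right of the cut is then an approximate ground state of the same Hamiltonian, with a penalty on the number of rows. We solve this problem using orthogonality on the torus, in the spirit of Johansson's log-gas approach to increasing subsequences \cite{Johansson}. Its solution gives the limit shape. It also gives the commutators of linear statistics with all creation and annihilation operators, and these determine the fluctuations. The Bethe ansatz is not used; its equations appear as the outcome.

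Here is the plan of the text. Section \ref{Prelim} collects facts on Macdonald functions and introduces the variational problem. Section \ref{Locality} proves locality, and Section \ref{Ground} analyzes approximate ground states. The limit theorems are stated and proved in Section \ref{Limit}. Appendix \ref{Krein} solves the variational problem for the multi-layer model and identifies the limiting field.

We write $(a;q)_{\infty} = \prod_{i \ge 0} (1 - aq^i)$ and $0^0 = 1$. The circle $\mathbb{T} = \mathbb{R}/2\pi\mathbb{Z}$ carries the measure $dm = d\theta / 2\pi$, and convolutions are taken with respect to it. For even $u$ we set $\hu(k) = \int u(\theta) \cos k\theta \, dm$. Constants may depend on $q$ and $t$, which are fixed throughout.

\section{Preliminaries}
\label{Prelim}

In this section we set up the objects used later. Section \ref{Functions} recalls two formulas for Macdonald functions, Section \ref{Measures} writes Macdonald measures as ground states, and Section \ref{Obstacle} introduces the problem that describes the limit shape.

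\subsection{Macdonald Functions}
\label{Functions}

We follow Chapter VI of \cite{Macdonald}. A partition $\lambda$ has size $|\lambda|$, column lengths $\lambda_1' \ge \lambda_2' \ge \cdots$, and length $\ell(\lambda) = \lambda_1'$. Set
\[
\kappa_k = \frac{1-t^k}{1-q^k} \in \big[ 1-t, (1-q)^{-1} \big], \qquad k \ge 1.
\]
Let $\Lambda = \mathbb{R}[p_1, p_2, \ldots]$ be the ring of symmetric functions with the Macdonald scalar product, and let $\cF$ be its completion. The adjoint of multiplication by $p_k$ is $p_k^* = k \kappa_k^{-1} \partial / \partial p_k$. The Macdonald functions $P_{\lambda}$ and $Q_{\lambda} = b_{\lambda} P_{\lambda}$ form dual bases, so the vectors $v_{\lambda} = b_{\lambda}^{1/2} P_{\lambda}$ form an orthonormal basis. Functions of $\lambda$ act on $\cF$ as diagonal operators; we write $\sE$ for $|\lambda|$ and $\sL$ for $\ell(\lambda)$. Then
\[
[p_k^*, p_l] = k \kappa_k^{-1} \mathbf{1}_{k=l}; \qquad \sE = \sum_{k \ge 1} \kappa_k p_k p_k^*.
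\]
We abbreviate $\mathsf{A}[\phi] = \langle \phi, \mathsf{A} \phi \rangle$. The operators $p_k$ and $p_k^*$ act on the form domain of $\sE$, and identities checked on $\Lambda$ extend to that domain by continuity. In particular, for $y \in \mathbb{R}$,
\begin{equation}
\label{ccr}
\| (p_k - y) \phi \|^2 = \| (p_k^* - y) \phi \|^2 + k \kappa_k^{-1} \| \phi \|^2.
\end{equation}

The first formula we need is the Pieri rule. Define $g_r \in \Lambda$ by
\begin{equation}
\label{gr}
G(y) = \sum_{r \ge 0} g_r y^r = \exp \bigg( \sum_{k \ge 1} \frac{\kappa_k}{k} p_k y^k \bigg).
\end{equation}
A \emph{move} $S$ is a finite multiset of columns, in which column $i$ has multiplicity $S(i)$. We write $\lambda + S$ for the diagram with column lengths $\lambda_i' + S(i)$. Then
\begin{equation}
\label{pieri}
g_r v_{\lambda} = \sum_{|S| = r} A(\lambda, S) v_{\lambda + S}, \qquad A(\lambda, S) = \prod_{i < l, \; S(i) \ne S(l)} w_{l-i} \big( \lambda_i' - \lambda_l' + S(i) \big)^{1/2},
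\end{equation}
where $S$ runs over \emph{sets} for which $\lambda + S$ is a partition, and
\[
w_r(d) = \frac{(1 - q^{r-1} t^d)(1 - q^{r+1} t^{d-1})}{(1 - q^r t^d)(1 - q^r t^{d-1})}.
\]
All arguments $d$ in \eqref{pieri} are at least $1$. We set $A(\lambda, S) = 0$ unless both $\lambda$ and $\lambda + S$ are partitions. Formula \eqref{pieri} is (6.24) of \cite[Chapter VI]{Macdonald}, written in terms of columns. Indeed, the hook factor $b_{\lambda}(s)$ of a box with arm $a$ and leg $d-1$ equals $\prod_{r > a} w_r(d)$. Hence Macdonald's coefficient $\varphi$ is the product of the $w$'s over pairs with $i \in S$ and $l \notin S$, and his $\psi$ is the product over pairs with $i \notin S$ and $l \in S$. In the basis $v_{\lambda}$, the coefficient is $(\varphi \psi)^{1/2}$.

The second formula is orthogonality on the torus; see (9.5) and Example 1 in Section VI.9 of \cite{Macdonald}. Evaluate symmetric functions at $e^{\mathrm{i}\theta_1}, \ldots, e^{\mathrm{i}\theta_n}$, so that $v_{\lambda}$ vanishes if $\ell(\lambda) > n$, and let
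\[
\Delta_n = \prod_{i \ne l} \frac{(e^{\mathrm{i}(\theta_i - \theta_l)}; q)_{\infty}}{(t e^{\mathrm{i}(\theta_i - \theta_l)}; q)_{\infty}} = \exp \bigg( - \sum_{i \ne l} \sum_{k \ge 1} \frac{\kappa_k}{k} \cos k(\theta_i - \theta_l) \bigg).
\]
For $\ell(\lambda), \ell(\mu) \le n$, we have
\begin{equation}
\label{torus}
\frac{1}{n!} \int_{\mathbb{T}^n} v_{\lambda} \overline{v_{\mu}} \, \Delta_n \, dm^{\otimes n} = \mathbf{1}_{\lambda = \mu} \, \omega_n(\lambda),
\end{equation}
where, with $(r,i)$ denoting the box in row $r$ and column $i$,
\begin{equation}
\label{omega}
\omega_n(\lambda) = \prod_{r=1}^n \frac{(t;q)_{\infty} (q t^{r-1}; q)_{\infty}}{(t^r; q)_{\infty} (q;q)_{\infty}} \prod_{(r,i) \in \lambda} \frac{1 - q^{i-1} t^{n-r+1}}{1 - q^i t^{n-r}} \le (q;q)_{\infty}^{-2n}.
\end{equation}

\subsection{Macdonald Measures as Ground States}
\label{Measures}

For a real sequence $a = (a_1, a_2, \ldots) \in \ell^2$, let $\rho_a$ be the specialization $p_k \mapsto a_k$. By the Cauchy identity,
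\[
F_a = \exp \bigg( \sum_{k \ge 1} \frac{\kappa_k}{k} a_k p_k \bigg) = \sum_{\lambda} Q_{\lambda}(\rho_a) P_{\lambda}; \qquad \| F_a \|^2 = e^{\cN(a)}, \quad \cN(a) = \sum_{k \ge 1} \frac{\kappa_k}{k} a_k^2.
\]
Put $\psi_a = F_a / \| F_a \|$. The Macdonald measure with both specializations equal to $\rho_a$ is
\[
\mathbb{P}_a[\lambda] = e^{-\cN(a)} P_{\lambda}(\rho_a) Q_{\lambda}(\rho_a) = \langle v_{\lambda}, \psi_a \rangle^2.
\]
Since $p_k^* \psi_a = a_k \psi_a$, the vector $\psi_a$ is the ground state of the nonnegative form
\begin{equation}
\label{ham}
\sH_a[\phi] = \sum_{k \ge 1} \kappa_k \| (p_k^* - a_k) \phi \|^2.
\end{equation}
If $a$ is finitely supported, then the Weyl operator $\sU_a = \exp \big( \sum_k k^{-1} \kappa_k a_k (p_k - p_k^*) \big)$ is unitary, and
\begin{equation}
\label{weyl}
\sU_a 1 = \psi_a; \qquad \sU_a^* p_k \sU_a = p_k + a_k; \qquad \sH_a = \sE - \sum_k \kappa_k a_k (p_k + p_k^*) + \sum_k \kappa_k a_k^2 = \sU_a \sE \sU_a^*.
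\end{equation}
The case $a = (\gamma, 0, 0, \ldots)$ is the Plancherel specialization, for which we write $\mathbb{P}_{\gamma}$, $\sU_{\gamma}$, and so on.

\begin{definition}
\label{process}
The \emph{Macdonald--Plancherel process} $\lambda(z)$, $|z| \le T$, is specified as follows. For points $-T = z_0 < z_1 \le \cdots \le z_m < z_{m+1} = T$, the probability that $\lambda(z_i) = \lambda^i$ for $1 \le i \le m$ is proportional to
\[
\prod_{i=0}^m \big\langle v_{\lambda^{i+1}}, \, e^{(z_{i+1} - z_i) g_1} e^{(z_{i+1} - z_i) g_1^*} v_{\lambda^i} \big\rangle, \qquad \lambda^0 = \lambda^{m+1} = \varnothing.
\]
Its \emph{lines} are $h_j(z) = \lambda_j'(z)$. For $q=0$, we call it the \emph{multi-layer $t$-PNG model}.
\end{definition}

Since $[g_1^*, g_1]$ is a scalar, this is the path measure of $e^{2T(g_1 + g_1^*)}$. For $q=0$, by \eqref{pieri}, each passage of a gap between $d-1$ and $d$ has weight $(1-t^d)^{1/2}$. Upward and downward passages are equal in number, which gives the description in Section \ref{Intro}.

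\begin{lem}
\label{multitime}
Let $\gamma_i = (T^2 - z_i^2)^{1/2}$ and $s_i = \artanh(z_i/T)$. For bounded functions $f_i$ on partitions,
\[
\mathbb{E} \prod_{i=1}^m f_i \big( \lambda(z_i) \big) = \big\langle 1, \, \widetilde{f}_m \, e^{-(s_m - s_{m-1}) \sE} \, \widetilde{f}_{m-1} \cdots e^{-(s_2 - s_1) \sE} \, \widetilde{f}_1 \, 1 \big\rangle, \qquad \widetilde{f}_i = \sU_{\gamma_i}^* f_i \sU_{\gamma_i}.
\]
In particular, $\lambda(z_i)$ has law $\mathbb{P}_{\gamma_i}$.
\end{lem}

\begin{proof}
Let $r \in (0,1]$. Applying both sides to the vectors $F_a$ shows that, for some constant $C>0$,
\[
\sU_{\gamma'} r^{\sE} \sU_{\gamma}^* = C \, e^{(\gamma' - r\gamma) g_1} r^{\sE} e^{(\gamma - r \gamma') g_1^*}.
\]
Take $(\gamma, \gamma', r) = (\gamma_i, \gamma_{i+1}, e^{s_i - s_{i+1}})$ and use $\gamma_i e^{\pm s_i} = T \pm z_i$. For $1 \le i < m$, the $i$-th factor in Definition \ref{process} is then proportional to
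\[
e^{s_{i+1} |\lambda^{i+1}| - s_i |\lambda^i|} \big\langle v_{\lambda^{i+1}}, \sU_{\gamma_{i+1}} r^{\sE} \sU_{\gamma_i}^* v_{\lambda^i} \big\rangle.
\]
The first and last factors are proportional to $e^{s_1 |\lambda^1|} \langle v_{\lambda^1}, \sU_{\gamma_1} 1 \rangle$ and $e^{-s_m |\lambda^m|} \langle \sU_{\gamma_m} 1, v_{\lambda^m} \rangle$. The exponentials cancel in the product. This proves the formula up to a constant, and both sides equal $1$ when all $f_i = 1$.
\end{proof}

\subsection{An Obstacle Problem}
\label{Obstacle}

Fix a real sequence $c \in \ell^2$ and $x>0$. For even, nonnegative $u \in L^2(\mathbb{T})$, define
\[
\cI_{c,x}(u) = \sum_{k \ge 1} \kappa_k \big( \hu(k) - c_k \big)^2 + x \, \hu(0); \qquad e(c,x) = \inf_u \cI_{c,x}(u).
\]
Note that $e(c,x)^{1/2}$ is Lipschitz in $c$. Further set
\[
V(\theta) = 2 \sum_{k \ge 1} \kappa_k c_k \cos k\theta; \qquad K(\theta) = 1 + 2 \sum_{k \ge 1} (1 - \kappa_k) \cos k\theta.
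\]
The function $K$ is smooth. For $q=0$ it is the Poisson kernel $(1-t^2) / |1 - te^{\mathrm{i}\theta}|^2$.

\begin{lem}
\label{minimizer}
The functional $\cI_{c,x}$ has a unique minimizer $u_x$. It is the unique even solution in $L^2(\mathbb{T})$ of
\begin{equation}
\label{obstacle}
u = \max \{ 0, \, V - x + K * u \}.
\end{equation}
\end{lem}

\begin{proof}
The functional is convex, continuous, and coercive on a closed convex cone, so it has a minimizer. Two minimizers have the same coefficients $\hu(k)$ for $k \ge 1$ by strict convexity, and hence the same $\hu(0)$. The gradient at $u$ is $v = u - (V - x + K*u)$. By convexity, $u$ is a minimizer if and only if $u \ge 0$, $v \ge 0$, and $uv = 0$. These conditions say that $u = \max\{0, u - v\}$.
\end{proof}

We denote the mean of the minimizer by $\Omega(x) = \hu_x(0)$.

\section{Locality of the Power Sums}
\label{Locality}

In this section we show that multiplication by $p_k$ acts locally on the columns of a diagram. Section \ref{Cut} uses this to split $p_k$ across a cut. Section \ref{Positivity} deduces that the $p_k$ behave like the Fourier coefficients of a positive measure of mass $\sL$.

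\subsection{Cutting a Diagram}
\label{Cut}

Fix $j \ge 1$. Given $\lambda$, let $\lambda^-$ be the partition with column lengths $\lambda_i' - \lambda_{j+1}'$ for $i \le j$, and let $\lambda^+$ be the partition with column lengths $\lambda_{j+1}', \lambda_{j+2}', \ldots$. The map $v_{\lambda} \mapsto v_{\lambda^-} \otimes v_{\lambda^+}$ identifies $\cF$ with $\cF_j \otimes \cF$, where $\cF_j$ is spanned by the diagrams with at most $j$ columns. Under this identification,
\begin{equation}
\label{split}
\sE = \sE \otimes 1 + 1 \otimes (\sE + j \sL); \qquad 1 \otimes \sL = \lambda_{j+1}'; \qquad \sX_j := 1 \otimes \sE = \sum_{i > j} \lambda_i'.
\end{equation}
Let $p_k^-$ be the compression of $p_k$ to $\cF_j$, and write $p_k v_{\lambda} = \sum_{|S| = k} B(\lambda, S) v_{\lambda + S}$.

\begin{prop}
\label{local}
For each $k \ge 1$, there are constants $C > 0$ and $\vartheta \in (0,1)$, independent of $\lambda$, $S$, and $j$, such that the following two statements hold.
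\begin{enumerate}
\item If $|S| = k$, then $|B(\lambda, S)| \le C \vartheta^{\diam S}$.
\item We have $p_k = p_k^- \otimes 1 + 1 \otimes p_k + \sR$, where $\sR$, $[\sX_j, \sR]$, and $[\sX_j, [\sX_j, \sR]]$ have norms at most $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\vartheta_0 \in (q,1)$. For $r, d \ge 1$, each of the four factors in $w_r(d)$ is at least $\min\{1-q, 1-t\}$ and differs from $1$ by at most $q^{r-1}$. Hence $|\log w_r(d)| \le C \vartheta_0^r$, and $A(\lambda, S) \le C$ for $|S| \le k$.

Let $S$ be a nonempty move with $|S| \le k$ that avoids column $j+1$, and put $D = \min_{i \in S} |i - j - 1|$. Split $S$ into its part $S^-$ to the left of that column and its part $S^+$ to the right, the latter shifted by $j$. Then $\lambda + S$ is a partition if and only if both $\lambda^{\pm} + S^{\pm}$ are, and in that case $(\lambda + S)^{\pm} = \lambda^{\pm} + S^{\pm}$.

Suppose first that $S$ is a set. A pair $i < l \le j+1$ contributes the same factor to $A(\lambda, S)$ and to $A(\lambda^-, S^-)$. A pair $j+1 \le i < l$ contributes the same factor to $A(\lambda, S)$ and to $A(\lambda^+, S^+)$. Every other factor in these three products comes from a pair $i < j+1 < l$ with a member in $S$, for which $l - i > D$. Therefore
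\begin{equation}
\label{factor}
A(\lambda, S) = A(\lambda^-, S^-) A(\lambda^+, S^+) + \mathcal{O}(\vartheta_0^D).
\end{equation}

Now let $S$ be a move of size $k$. Taking the logarithm in \eqref{gr} gives
\begin{equation}
\label{log}
\frac{\kappa_k}{k} B(\lambda, S) = \sum_{n=1}^k \frac{(-1)^{n-1}}{n} \sum_{S_1 + \cdots + S_n = S} \; \prod_{i=1}^n A(\lambda + S_1 + \cdots + S_{i-1}, S_i),
\end{equation}
where the $S_i$ are nonempty sets. The number of terms is bounded in terms of $k$, so $|B| \le C$. If $S$ avoids column $j+1$, insert \eqref{factor} into \eqref{log}. The main term is a matrix element of $\log (G^- \otimes G)$, where $G^-$ is the compression of $G(y)$ to $\cF_j$. This logarithm equals $\log G^- \otimes 1 + 1 \otimes \log G$. Moreover, $\log G^-$ is the compression of $\log G$, since multiplication never removes a column. Thus
\begin{equation}
\label{additive}
B(\lambda, S) = B(\lambda^-, S^-) \mathbf{1}_{S^+ = \varnothing} + B(\lambda^+, S^+) \mathbf{1}_{S^- = \varnothing} + \mathcal{O}(\vartheta_0^D).
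\end{equation}

If $\diam S \ge 2k$, choose $j+1$ in the middle of the largest gap of $S$. Then $D \ge \lfloor \diam S / 2k \rfloor$, and both indicators in \eqref{additive} vanish. This proves the first statement.

For the second, call an operator a \emph{weighted shift} if it sends distinct basis vectors to multiples of distinct basis vectors. Its norm is the supremum of its coefficients. The operator $\sR$ is the sum of three families of weighted shifts, each indexed by moves:
\begin{itemize}
\item the error terms in \eqref{additive}, for moves that avoid column $j+1$;
\item the terms of $p_k$ that add a box to column $j+1$;
\item the negatives of the terms of $1 \otimes p_k$ that add a box to the first column of $\lambda^+$.
\end{itemize}
By \eqref{additive} and the first statement, each shift has norm at most $C \min\{\vartheta_0^D, \vartheta^{\diam S}\}$, with $D=0$ in the last two families. At most $2(2 \diam S + 1)^k$ moves have given values of $D$ and $\diam S$, so the sum of the norms is bounded uniformly in $j$. Each shift changes $\sX_j$ by a constant between $0$ and $k$, so the commutators are bounded as well.
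\end{proof}

\subsection{Positivity}
\label{Positivity}

\begin{lem}
\label{positive}
For every even trigonometric polynomial $g \ge 0$, there is a constant $C_g$ such that
\[
\widehat{g}(0) \sL + \sum_{k \ge 1} \widehat{g}(k) (p_k + p_k^*) \ge -C_g.
\]
\end{lem}

\begin{proof}
The terms of $p_k$ that change $\sL$ come from moves containing column $1$. By Proposition \ref{local}, their sum is bounded. It therefore suffices to bound from below the compression of our operator to $\{\sL = n\}$, uniformly in $n \ge 1$.

By \eqref{torus}, the functions $\omega_n(\lambda)^{-1/2} v_{\lambda}$ with $\ell(\lambda) = n$ are orthonormal on $\mathbb{T}^n$. Between them, multiplication by $p_k$ has matrix elements
\[
B(\lambda, S) \big( \omega_n(\lambda + S) / \omega_n(\lambda) \big)^{1/2} = B(\lambda, S) \big( 1 + \mathcal{O}(\vartheta_0^{\min S}) \big),
\]
by \eqref{omega}. Since $\sum_{|S| = k} \vartheta_0^{\min S} \vartheta^{\diam S} < \infty$, this matrix differs from the compression of $p_k$ to $\{\sL = n\}$ by an operator of bounded norm. On $\mathbb{T}^n$, multiplication by
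\[
n \widehat{g}(0) + \sum_{k \ge 1} \widehat{g}(k) (p_k + \overline{p_k}) = \sum_{i=1}^n g(\theta_i)
\]
is a nonnegative operator, and so is any compression of it.
\end{proof}

\section{Approximate Ground States}
\label{Ground}

In this section we describe the part of a low-energy state that lies to the right of a cut. Throughout, $N \to \infty$ and $j = j_N$ satisfies $j/N \to x > 0$. Let $\Pi_n$ be the projection onto $\{\sL \le n\}$. Multiplication never removes a row, so
\begin{equation}
\label{ideal}
\Pi_n p_k = \Pi_n p_k \Pi_n.
\end{equation}

\subsection{Trial Vectors}

\begin{lem}
\label{trial}
If $c$ is finitely supported, then there are unit vectors $\chi_N \in \cF$ such that
\[
\limsup_{N \to \infty} N^{-2} (\sH_{Nc} + j \sL)[\chi_N] \le e(c,x).
\]
\end{lem}

\begin{proof}
Strictly positive even trigonometric polynomials $u$ are dense in the domain of $\cI_{c,x}$. So it suffices to prove the bound with $\cI_{c,x}(u)$ on the right side, for one such $u$. Choose $k_0$ with $\hu(k) = c_k = 0$ for $k > k_0$. Set $n = \lceil N \hu(0) \rceil$ and $a_k = N \hu(k)$ for $k \ge 1$. For $b \in \mathbb{R}^{k_0}$, define the smooth function
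\[
f(b) = \log \| \Pi_n F_b \|^2 - \cN(b) \le 0.
\]

We first show that $f(a) \ge -CN \log N$. By \eqref{torus} and \eqref{omega},
\[
\| \Pi_n F_a \|^2 \ge \frac{(q;q)_{\infty}^{2n}}{n!} \int_{\mathbb{T}^n} |F_a|^2 \Delta_n \, dm^{\otimes n}.
\]
Apply Jensen's inequality with $n$ independent samples from the density $\mu = u / \hu(0)$. The logarithm of the last integral is at least
\[
2n \sum_k \frac{\kappa_k}{k} a_k \widehat{\mu}(k) - n(n-1) \sum_k \frac{\kappa_k}{k} \widehat{\mu}(k)^2 - n \int \mu \log \mu \, dm.
\]
Since $n \widehat{\mu}(k) = a_k + \mathcal{O}(1)$, this equals $\cN(a) + \mathcal{O}(N)$, and the claim follows.

Now let $b$ maximize $f(b) - |b-a|^2$, and put $\chi_N = \Pi_n F_b / \| \Pi_n F_b \|$. Then $|b-a|^2 \le -f(a) \le CN \log N$. We have $\partial_{b_k} F_b = k^{-1} \kappa_k p_k F_b$. So, by \eqref{ideal}, the first-order condition at $b$ reads
\[
k^{-1} \kappa_k \big( p_k[\chi_N] - b_k \big) = b_k - a_k, \qquad k \le k_0.
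\]
Hence $p_k[\chi_N] = N \hu(k) + o(N)$ for $k \le k_0$. Moreover $\sE F_b = \sum_k \kappa_k b_k p_k F_b$, and so
\[
\sE[\chi_N] = \sum_k \kappa_k b_k \, p_k[\chi_N] = N^2 \sum_k \kappa_k \hu(k)^2 + o(N^2).
\]
Inserting these values and $\sL[\chi_N] \le n$ into \eqref{weyl} gives $(\sH_{Nc} + j\sL)[\chi_N] \le N^2 \cI_{c,x}(u) + o(N^2)$.
\end{proof}

\subsection{Rigidity}

The next proposition is the main step toward both limit theorems.

\begin{prop}
\label{rigid}
Let $c \in \ell^2$, and let $\phi_N \in \cF$ be unit vectors with $\sH_{Nc}[\phi_N] = o(N^2)$. Then, for each $k \ge 1$,
\begin{equation}
\label{charges}
\big\| \big( 1 \otimes p_k^* - N \hu_x(k) \big) \phi_N \big\| = o(N); \qquad \big\| \big( 1 \otimes p_k - N \hu_x(k) \big) \phi_N \big\| = o(N).
\end{equation}
Furthermore,
\begin{equation}
\label{length}
\sum_{\lambda} \langle v_{\lambda}, \phi_N \rangle^2 \, \big| N^{-1} \lambda_{j+1}' - \Omega(x) \big| \longrightarrow 0.
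\end{equation}
\end{prop}

\begin{proof}
We first show that $\phi_N$ has nearly minimal energy to the right of the cut, that is,
\begin{equation}
\label{right}
\limsup_{N \to \infty} N^{-2} \big( 1 \otimes (\sH_{Nc} + j\sL) \big)[\phi_N] \le e(c,x).
\end{equation}
Let $c'$ be finitely supported. By \eqref{weyl}, \eqref{split}, and Proposition \ref{local},
\begin{equation}
\label{decouple}
\sH_{Nc'} = \sH^- \otimes 1 + 1 \otimes (\sH_{Nc'} + j\sL) + \mathcal{O}(N)
\end{equation}
for some operator $\sH^-$ on $\cF_j$, where the error is in operator norm. Evaluate this on $\zeta \otimes \chi_N$, where $\zeta \in \cF_j$ is any unit vector in the form domain and $\chi_N$ is given by Lemma \ref{trial} for $c'$. Since $\sH_{Nc'} \ge 0$, we get $\sH^- \ge -N^2 \big( e(c',x) + o(1) \big)$. Evaluating \eqref{decouple} on $\phi_N$ now yields
\[
\big( 1 \otimes (\sH_{Nc'} + j\sL) \big)[\phi_N] \le \sH_{Nc'}[\phi_N] + N^2 \big( e(c',x) + o(1) \big).
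\]
By \eqref{ham} and the triangle inequality, the square roots of both forms in this display are Lipschitz in $Nc' \in \ell^2$, uniformly in $N$. Letting $N \to \infty$ and then $c' \to c$ proves \eqref{right}.

From now on $p_k$, $\sL$, and $\Pi_n$ act on the right factor. Put $y_0^N = N^{-1} \sL[\phi_N]$ and $y_k^N = N^{-1} p_k[\phi_N]$. The quantity in \eqref{right} equals
\begin{equation}
\label{squares}
\sum_{k \ge 1} \kappa_k (y_k^N - c_k)^2 + \frac{j}{N} y_0^N + \sum_{k \ge 1} \kappa_k \big\| (N^{-1} p_k^* - y_k^N) \phi_N \big\|^2.
\end{equation}
So the $y_k^N$ are bounded, and any subsequence has a further subsequence along which $y_k^N \to y_k$ for all $k \ge 0$. By Fatou's lemma, $(y_k) \in \ell^2$, so $y_k = \hu(k)$ for some even $u \in L^2(\mathbb{T})$. Lemma \ref{positive} gives $\int ug \, dm \ge 0$ for every even trigonometric polynomial $g \ge 0$. Hence $u \ge 0$.

By Fatou's lemma again, the first two terms of \eqref{squares} have lower limit at least $\cI_{c,x}(u)$. Comparing with \eqref{right} shows that $u = u_x$ and that the third term tends to $0$. This proves the first estimate in \eqref{charges}, and the second follows from \eqref{ccr}. It also shows that $y_0^N \to \Omega(x)$.

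Since the mean converges, \eqref{length} will follow once we show that $\| \Pi_n \phi_N \| \to 0$ for $n = \lfloor (\Omega(x) - \varepsilon) N \rfloor$ and each $\varepsilon \in (0, \Omega(x))$. Suppose instead that this norm stays bounded below along a subsequence. By \eqref{ideal} and \eqref{charges},
\[
p_k[\Pi_n \phi_N] = \langle \Pi_n \phi_N, p_k \phi_N \rangle = N \hu_x(k) \| \Pi_n \phi_N \|^2 + o(N).
\]
Lemma \ref{positive}, applied to $\Pi_n \phi_N$, then gives $\int (u_x - \varepsilon) g \, dm \ge 0$ for all $g$ as above. So $u_x - \varepsilon \ge 0$. But $\cI_{c,x}(u_x - \varepsilon) < \cI_{c,x}(u_x)$, a contradiction.
\end{proof}

\section{Asymptotics}
\label{Limit}

In this section we prove the limit theorems. Section \ref{Shape} treats the limit shape, and Section \ref{Gauss} the fluctuations of one partition. Section \ref{Field} combines them for the multi-layer model.

\subsection{Limit Shape}
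\label{Shape}

\begin{thm}
\label{shape}
Fix $q,t \in [0,1)$, and let $a^N \in \ell^2$ be real sequences such that $a^N / N \to c$ in $\ell^2$. Sample $\lambda$ from the Macdonald measure $\mathbb{P}_{a^N}$. Then, for every $x>0$,
\[
\lim_{N \to \infty} \mathbb{E} \, \big| N^{-1} \lambda_{\lfloor Nx \rfloor + 1}' - \Omega(x) \big| = 0,
\]
where $\Omega(x) = \int u_x \, dm$ and $u_x$ is the even solution of \eqref{obstacle}.
\end{thm}

\begin{proof}
We have $\sH_{Nc}[\psi_{a^N}] = \sum_k \kappa_k (a_k^N - Nc_k)^2 = o(N^2)$, so \eqref{length} applies.
\end{proof}

\begin{example}
The Plancherel case is $c = (1,0,0,\ldots)$, with $V = 2\kappa_1 \cos\theta$. If $q=t$, then $K \equiv 1$, and \eqref{obstacle} becomes $\Omega = \int \max\{0, 2\cos\theta - x + \Omega\} \, dm$. This is the curve of \cite{LS, VK}.
\end{example}

\begin{example}
If both specializations consist of $N$ variables equal to $y \in (0,1)$, then $c_k = y^k$.
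\end{example}

\begin{example}
Consider the Macdonald weight on plane partitions from \cite{Vuletic}, with volume parameter $r = e^{-1/N}$. It defines a Macdonald process, whose $m$-th diagonal slice has specializations $(r^{1/2}, r^{3/2}, \ldots)$ and $(r^{|m| + 1/2}, r^{|m| + 3/2}, \ldots)$. By homogeneity, the law of this slice is $\mathbb{P}_a$ with $a_k = r^{k|m|/2} / \big( 2 \sinh(k/2N) \big)$. If $m/N \to s$, then Theorem \ref{shape} applies with $c_k = k^{-1} e^{-k|s|/2}$. This gives the limit shape of the plane partition on every slice; the case $q=t$ is treated in \cite{OR}.
\end{example}

\subsection{Gaussian Fluctuations}
\label{Gauss}

Let $\xi_k(s)$, for $k \ge 1$, be independent stationary Ornstein--Uhlenbeck processes with covariances $e^{-k|s-s'|}$, and write $\xi_k = \xi_k(0)$. We use the standard identification of $\cF$ with the $L^2$ space of the Gaussian variables $(\xi_k)$. Under it, $p_k + p_k^*$ is multiplication by $(k/\kappa_k)^{1/2} \xi_k$, the subspace $\Lambda$ consists of the polynomials, and $e^{-s\sE}$ is the transition semigroup of $(\xi_k(s))$.

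Let $c$ be finitely supported, $x>0$, and $j = \lfloor Nx \rfloor$. Define the self-adjoint operators
\[
\sY_x^N = N^{-1} \sU_{Nc}^* \big( \sX_j - \sX_j[\psi_{Nc}] \big) \sU_{Nc}; \qquad \sY_x = \sum_{k \ge 1} \kappa_k \hu_x(k) (p_k + p_k^*) = \sum_{k \ge 1} (k\kappa_k)^{1/2} \hu_x(k) \xi_k.
\]
The last series converges, because $u_x$ is Lipschitz by \eqref{obstacle}.

\begin{prop}
\label{strong}
For each $f \in \Lambda$, we have $\sY_x^N f \to \sY_x f$ in $\cF$. Consequently, $e^{\mathrm{i}\beta \sY_x^N} \to e^{\mathrm{i}\beta \sY_x}$ strongly on the complexification of $\cF$, for each $\beta \in \mathbb{R}$.
\end{prop}

\begin{proof}
Abbreviate $\sU = \sU_{Nc}$, $\psi = \psi_{Nc}$, and $\sH = \sH_{Nc}$. All vectors to which we apply commutators lie in the domain of every power of $\sE$. Proposition \ref{local} gives, in operator norm,
\begin{equation}
\label{commutators}
[\sX_j, p_k] = k \, (1 \otimes p_k) + \mathcal{O}(1); \qquad [\sX_j, [\sX_j, p_k]] = k^2 \, (1 \otimes p_k) + \mathcal{O}(1).
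\end{equation}
For $f \in \Lambda$ we have $\sH[\sU f] = \sE[f]$, which does not depend on $N$. So \eqref{charges} applies to $\sU f / \|f\|$. Together with \eqref{weyl} and \eqref{commutators}, it shows that
\begin{equation}
\label{limitccr}
[\sY_x^N, p_k] f \longrightarrow k \hu_x(k) f; \qquad [p_k^*, \sY_x^N] f \longrightarrow k \hu_x(k) f.
\end{equation}
The operator $\sY_x$ satisfies these relations exactly.

Consider first $f = 1$, and let $\eta_N = \sY_x^N 1$. Since $\sH \psi = 0$,
\begin{equation}
\label{fsum}
\sE[\eta_N] = \frac{\sH[\sX_j \psi]}{N^2} = \frac{\big\langle \psi, [\sX_j, [\sH, \sX_j]] \psi \big\rangle}{2N^2} = \frac{1}{N} \sum_k \kappa_k c_k \big\langle \psi, [\sX_j, [\sX_j, p_k]] \psi \big\rangle.
\end{equation}
This is bounded, by \eqref{commutators} and \eqref{charges}. Also $\langle 1, \eta_N \rangle = 0$. The eigenspaces of $\sE$ are finite-dimensional, so $(\eta_N)$ is precompact in $\cF$. By \eqref{limitccr}, $p_k^* \eta_N \to k \hu_x(k) \cdot 1$. Thus any limit point $\eta$ has $\langle p_k, \eta \rangle = k \hu_x(k)$, and is orthogonal to $1$ and to all products of two or more power sums. This forces $\eta = \sY_x 1$.

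Now induct on the degree, and assume that the convergence holds for $f$ and $p_k^* f$. By \eqref{limitccr},
\[
p_k^* \sY_x^N f = \sY_x^N p_k^* f + [p_k^*, \sY_x^N] f
\]
converges. By \eqref{ccr}, the sequence $p_k \sY_x^N f$ is then Cauchy, and its limit is $p_k \sY_x f$ because $p_k$ is closed. Using \eqref{limitccr} once more gives $\sY_x^N p_k f \to \sY_x p_k f$. This proves the first claim.

Polynomials form a core for multiplication by the Gaussian variable $\sY_x$. Convergence of self-adjoint operators on a core of the limit implies strong resolvent convergence, and hence strong convergence of the unitary groups \cite[Theorems VIII.25 and VIII.21]{RS}.
\end{proof}

\begin{thm}
\label{clt}
Fix $q,t \in [0,1)$ and a finitely supported real sequence $c$, and sample $\lambda$ from $\mathbb{P}_{Nc}$. Then, jointly in distribution for finitely many $x>0$,
\[
\frac{1}{N} \sum_{i > Nx} \big( \lambda_i' - \mathbb{E} \lambda_i' \big) \longrightarrow \sum_{k \ge 1} (k \kappa_k)^{1/2} \, \hu_x(k) \, \xi_k.
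\]
The covariances converge as well.
\end{thm}

\begin{proof}
The joint characteristic function is $\big\langle 1, \prod_i e^{\mathrm{i} \beta_i \sY_{x_i}^N} 1 \big\rangle$, and the covariances are $\langle \sY_x^N 1, \sY_{x'}^N 1 \rangle$. Both converge by Proposition \ref{strong}.
\end{proof}

\subsection{The Inhomogeneous Free Field}
\label{Field}

We now take $c = (1,0,0,\ldots)$ and assume $q \le t$, which includes the multi-layer $t$-PNG model. The case $q > t$ reduces to this one. Indeed, by Macdonald's duality \cite[(VI.5.1)]{Macdonald}, transposing the diagrams interchanges $q$ and $t$ and replaces $T$ by $\kappa_1 T$.

For $\alpha \in (0, \pi)$ and a function $f$ on $\mathbb{T}$, define its \emph{dressing} $\cD_{\alpha} f$ on all of $\mathbb{T}$ by
\begin{equation}
\label{dress}
\cD_{\alpha} f(\theta) = f(\theta) + \int_{-\alpha}^{\alpha} K(\theta - \theta') \, \cD_{\alpha} f(\theta') \, dm(\theta').
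\end{equation}
Appendix \ref{Krein} shows that this equation has a unique solution. Set
\[
Z(\alpha) = \cD_{\alpha} 1(\alpha); \qquad \varphi_k(\alpha) = \int_{-\alpha}^{\alpha} \cD_{\alpha} 1(\theta) \cos k\theta \, dm; \qquad x(\alpha) = \frac{2\kappa_1 \, (\cD_{\alpha} \cos)(\alpha)}{Z(\alpha)}.
\]

\begin{prop}
\label{bethe}
The following two statements hold.
\begin{enumerate}
\item The map $\alpha \mapsto x(\alpha)$ is a decreasing diffeomorphism from $(0,\pi)$ onto $(0, 2\kappa_1)$; denote its inverse by $\alpha(x)$. For $x \ge 2\kappa_1$ we have $u_x = 0$. For $x < 2\kappa_1$, the support of $u_x$ is $[-\alpha(x), \alpha(x)]$, and
\[
\Omega(x) = 2\kappa_1 \varphi_1 \big( \alpha(x) \big) - x \varphi_0 \big( \alpha(x) \big); \qquad \hu_x(k) = \int_x^{2\kappa_1} \varphi_k \big( \alpha(y) \big) dy.
\]
\item The functions $\varphi_k$ with $k \ge 1$ form an orthogonal basis of $L^2 \big( (0,\pi), Z^{-2} d\alpha \big)$, with squared norms $(2\pi k^2 \kappa_k)^{-1}$. They are eigenfunctions, with eigenvalues $k^2$, of the Friedrichs extension of $-Z^2 \partial_{\alpha} Z^{-2} \partial_{\alpha}$ from $C_c^{\infty}(0,\pi)$.
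\end{enumerate}
\end{prop}

We prove this in Appendix \ref{Krein}. By its second part and separation of variables, the Green function of $-\pi \nabla \cdot Z^{-2} \nabla$ on the strip $(0,\pi) \times \mathbb{R}$ is
\[
\frac{1}{\pi} \sum_{k \ge 1} \frac{\varphi_k(\alpha) \varphi_k(\alpha')}{\| \varphi_k \|^2} \cdot \frac{e^{-k|s-s'|}}{2k} = \sum_{k \ge 1} k \kappa_k \, \varphi_k(\alpha) \varphi_k(\alpha') \, e^{-k|s-s'|}.
\]
So the inhomogeneous Gaussian free field with action $\frac{\pi}{2} \iint Z^{-2} |\nabla \Phi|^2$ is given by
\[
\Phi(\alpha, s) = \sum_{k \ge 1} (k\kappa_k)^{1/2} \varphi_k(\alpha) \, \xi_k(s),
\]
where the series is integrated against test functions term by term.

\begin{thm}
\label{field}
Fix $0 \le q \le t < 1$, and let $h_j$ be the lines of the Macdonald--Plancherel process on $[-T,T]$. Fix $s_1, \ldots, s_m \in \mathbb{R}$ and continuous, compactly supported functions $f_1, \ldots, f_m$ on $(0, \infty)$. Set $z_i = T \tanh s_i$ and $\gamma_i = (T^2 - z_i^2)^{1/2}$. Then, as $T \to \infty$, jointly in distribution for $1 \le i \le m$,
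\[
\frac{1}{\gamma_i} \sum_{j \ge 1} f_i \Big( \frac{j}{\gamma_i} \Big) \big( h_j(z_i) - \mathbb{E} h_j(z_i) \big) \longrightarrow \int_0^{2\kappa_1} f_i(x) \, \Phi \big( \alpha(x), s_i \big) \, dx.
\]
\end{thm}

\begin{proof}
We may assume $s_1 \le \cdots \le s_m$. Suppose first that $f_i = \mathbf{1}_{(x_i, \infty)}$ with $x_i > 0$. By Lemma \ref{multitime}, the joint characteristic function of the left sides is
\[
\big\langle 1, \, e^{\mathrm{i} \beta_m \sY_{x_m}^{\gamma_m}} e^{-(s_m - s_{m-1}) \sE} \cdots e^{-(s_2 - s_1) \sE} e^{\mathrm{i} \beta_1 \sY_{x_1}^{\gamma_1}} 1 \big\rangle.
\]
All factors are contractions, so by Proposition \ref{strong} this converges to the same expression with $\sY_{x_i}$ in place of $\sY_{x_i}^{\gamma_i}$. By the Markov property, the limit is the characteristic function of the variables $\sum_k (k\kappa_k)^{1/2} \hu_{x_i}(k) \xi_k(s_i)$. By Proposition \ref{bethe}, these are the right sides in the theorem. Since the $s_i$ may coincide, the theorem follows for linear combinations of such indicators.

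To pass to continuous test functions, let $\sX = \sum_j a_j \lambda_j'$ with finitely many nonzero $a_j$. By \eqref{weyl}, $\sH_{\gamma}$ has spectral gap $1$. The computation in \eqref{fsum} therefore gives
\[
\Var_{\mathbb{P}_{\gamma}}(\sX) \le \sH_{\gamma}[\sX \psi_{\gamma}] = \gamma \kappa_1 \big\langle \psi_{\gamma}, [\sX, [\sX, p_1]] \psi_{\gamma} \big\rangle \le C \gamma \sum_j a_j^2,
\]
because the coefficients $B(\lambda, \{j\})$ are bounded. So, for test functions $f$ supported in a fixed compact subset of $(0,\infty)$, the left side has variance at most $C \| f \|_{\infty}^2$ for large $T$. The right side inherits this bound for step functions, and then for their uniform limits by Fatou's lemma applied to the series in $k$. Approximating each $f_i$ uniformly by step functions completes the proof.
\end{proof}

\begin{rem}
\label{notGFF}
The field $\Phi/Z$ has covariance $\big( \pi (-\nabla^2 + U) \big)^{-1}$, where $U = Z \cdot (1/Z)''$. If $q=t$, then $1/Z = 1 - \alpha/\pi$ and $U=0$. We then get the ordinary Gaussian free field, whose restriction to fixed $s$ is the Poissonized form of Kerov's Gaussian process. If $q<t$, then $U \not\equiv 0$. Otherwise the functions $S_k$ of Appendix \ref{Krein}, which satisfy $-S_k'' + U S_k = k^2 S_k$, $S_k(0) = 0$, and $S_k'(0) = k$, would equal $\sin k\alpha$. This contradicts \eqref{orthogonal}, since $\kappa_k \ne 1$.
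\end{rem}

\appendix

\section{Proof of Proposition \ref{bethe}}
\label{Krein}

In this appendix we study \eqref{dress} as the arc varies. The resulting differential equations form a Krein system; see \cite{Denisov} for the general theory. We derive what we need directly.

\subsection{The Kernel}

The function $K$ is even, strictly positive, and nonincreasing on $[0,\pi]$. This is clear if $q=t$ or $q=0$. Otherwise, write $q = e^{-2b}$ and $t = e^{-2(b-a)}$ with $0<a<b$, so that
\[
1 - \kappa_k = e^{-(b-a)k} \, \frac{\sinh ak}{\sinh bk}.
\]
Both factors are completely monotone functions of $k^2$, the second by the product formula for $\sinh$. The right side tends to $a/b$ as $k \to 0$. So $K$ is the constant $1 - a/b$ plus a mixture of heat kernels on $\mathbb{T}$, each of which decreases on $[0,\pi]$.

Since $K>0$ and $\int K \, dm = 1$, the integral operator in \eqref{dress} is a strict contraction in the supremum norm for $\alpha < \pi$. So $\cD_{\alpha}$ is given by its Neumann series, preserves parity, and depends smoothly on $\alpha$. Also $Z \ge 1$. We have
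\[
\cD_{\alpha} f(\theta) = f(\theta) + \int_{-\alpha}^{\alpha} R_{\alpha}(\theta, \theta') f(\theta') \, dm(\theta'), \qquad R_{\alpha}(\cdot, \theta') = \cD_{\alpha} K(\cdot - \theta'),
\]
and the kernel $R_{\alpha}$ is symmetric.

Odd functions have two further properties. First, $K(\theta - \theta') \ge K(\theta + \theta')$ for $\theta, \theta' \in [0,\pi]$. Hence
\begin{equation}
\label{sine}
\cD_{\alpha} \sin(\theta) \ge \sin\theta > 0, \qquad \theta \in (0,\pi).
\end{equation}
Second, $0 \le 1 - \kappa_k \le t$, so convolution with $K$ has norm at most $t$ on odd $L^2$ functions. Therefore, for odd $f$, the dressing extends continuously to $\alpha = \pi$, and uniformly in $\alpha$ we have
\begin{equation}
\label{odd}
\| \cD_{\alpha} f - f \|_{C^1} \le C \| f \|_{L^2}.
\end{equation}

\subsection{Differential Equations}

Let $f$ be smooth, and write $f_{\pm} = \cD_{\alpha} f(\pm \alpha)$. Differentiating \eqref{dress} in $\alpha$, and then in $\theta$ with an integration by parts, gives
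\begin{equation}
\label{derivatives}
\begin{aligned}
\partial_{\alpha} \cD_{\alpha} f &= \tfrac{1}{2\pi} \big( R_{\alpha}(\cdot, \alpha) f_+ + R_{\alpha}(\cdot, -\alpha) f_- \big); \\
\partial_{\theta} \cD_{\alpha} f &= \cD_{\alpha}(f') - \tfrac{1}{2\pi} \big( R_{\alpha}(\cdot, \alpha) f_+ - R_{\alpha}(\cdot, -\alpha) f_- \big).
\end{aligned}
\end{equation}
The first identity and the symmetry of $R_{\alpha}$ imply
\begin{equation}
\label{bilinear}
\frac{d}{d\alpha} \int_{-\alpha}^{\alpha} g \, \cD_{\alpha} f \, dm = \frac{f_+ g_+ + f_- g_-}{2\pi}.
\end{equation}
Let $C_k(\alpha)$ and $S_k(\alpha)$ be the values of $f_+$ for $f = \cos k\theta$ and $f = \sin k\theta$, and put $\beta(\alpha) = \pi^{-1} R_{\alpha}(\alpha, -\alpha)$. Adding the two identities in \eqref{derivatives} at $\theta = \alpha$ gives
\[
C_k' = -k S_k + \beta C_k; \qquad S_k' = k C_k - \beta S_k; \qquad Z' = \beta Z.
\]
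Thus $(C_k/Z)' = -k S_k / Z$ and $(Z S_k)' = k Z C_k$. By \eqref{bilinear}, $\varphi_k' = Z C_k / \pi$. Both $\varphi_k$ and $Z S_k$ vanish at $0$, so for $k \ge 1$,
\begin{equation}
\label{sturm}
\varphi_k = \frac{Z S_k}{\pi k}; \qquad \big( Z^{-2} \varphi_k' \big)' = -k^2 Z^{-2} \varphi_k.
\end{equation}

\subsection{Solution of the Obstacle Problem}

For $x \ge 2\kappa_1$, the function $u=0$ solves \eqref{obstacle}. For $\alpha \in (0,\pi)$, let $\epsilon_{\alpha} = \cD_{\alpha} \big( 2\kappa_1 \cos\theta - x(\alpha) \big)$. By the definition of $x(\alpha)$, it vanishes at $\pm\alpha$. So \eqref{derivatives} gives
\[
\partial_{\theta} \epsilon_{\alpha} = -2\kappa_1 \cD_{\alpha} \sin; \qquad \partial_{\alpha} \epsilon_{\alpha} = -x'(\alpha) \, \cD_{\alpha} 1.
\]
By \eqref{sine}, $\epsilon_{\alpha}$ is positive inside the arc $(-\alpha, \alpha)$ and negative outside its closure. Hence $\max\{0, \epsilon_{\alpha}\}$ solves \eqref{obstacle} with $x = x(\alpha)$.

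Integrating the equation for $\epsilon_{\alpha}$ over $\mathbb{T}$ shows that $x(\alpha) = \int \max\{0, -\epsilon_{\alpha}\} \, dm > 0$. By \eqref{odd}, the functions $\epsilon_{\alpha}$ are uniformly Lipschitz, so $x(\alpha) \to 0$ as $\alpha \to \pi$. Also $x(0+) = 2\kappa_1$ and $x' = -2\kappa_1 S_1 / Z < 0$. This shows that $x(\alpha)$ is a diffeomorphism as claimed, and Lemma \ref{minimizer} gives $u_{x(\alpha)} = \max\{0, \epsilon_{\alpha}\}$.

By the symmetry of $R_{\alpha}$, the mean of this function is $2\kappa_1 \varphi_1 - x \varphi_0$. Finally,
\[
\frac{d}{d\alpha} \hu_{x(\alpha)}(k) = \int_{-\alpha}^{\alpha} \partial_{\alpha} \epsilon_{\alpha} \cos k\theta \, dm = -x'(\alpha) \varphi_k(\alpha).
\]
Integrating from $\alpha = 0$ completes the proof of the first statement.

\subsection{The Eigenbasis}

Apply \eqref{bilinear} to $\sin k\theta$ and $\sin l\theta$, and integrate over $(0,\pi)$. Since $\cD_{\pi} \sin k\theta = \kappa_k^{-1} \sin k\theta$, we obtain
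\begin{equation}
\label{orthogonal}
\int_0^{\pi} S_k S_l \, d\alpha = \frac{\pi}{2\kappa_k} \mathbf{1}_{k=l}.
\end{equation}
On odd functions, identified with $L^2(0,\pi)$, the map $f \mapsto f_+$ is
\[
f_+(\alpha) = f(\alpha) + \int_0^{\alpha} \big( R_{\alpha}(\alpha, \theta) - R_{\alpha}(\alpha, -\theta) \big) f(\theta) \, dm(\theta).
\]
Its kernel is the dressing of the odd function $K(\cdot - \theta) - K(\cdot + \theta)$, evaluated at $\alpha$, and so is bounded by \eqref{odd}. The identity plus a Volterra operator with bounded kernel is invertible. Hence the $S_k$, being the images of the $\sin k\theta$, are complete in $L^2(0,\pi)$. Together with \eqref{sturm} and \eqref{orthogonal}, this shows that the $\varphi_k$ form an orthogonal basis with the stated norms.

It remains to check that $\varphi_k$ lies in the form domain of the Friedrichs extension. The function $\cD_{\alpha} \sin k\theta$ vanishes at $0$ and $\pi$, and is uniformly Lipschitz by \eqref{odd}. So $|S_k(\alpha)| \le C \min\{\alpha, \pi - \alpha\}$, with $C$ depending on $k$. Let $\chi_{\delta} \in C_c^{\infty}(0,\pi)$ take values in $[0,1]$, equal $1$ on $[\delta, \pi - \delta]$, and satisfy $|\chi_{\delta}'| \le 2/\delta$. By \eqref{sturm} and integration by parts,
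\[
\int_0^{\pi} Z^{-2} \big( (\chi_{\delta} \varphi_k)' \big)^2 d\alpha = k^2 \int_0^{\pi} Z^{-2} \chi_{\delta}^2 \varphi_k^2 \, d\alpha + \frac{1}{\pi^2 k^2} \int_0^{\pi} (\chi_{\delta}')^2 S_k^2 \, d\alpha,
\]
and the last term is $\mathcal{O}(\delta)$. Thus $\chi_{\delta} \varphi_k$ converges to $\varphi_k$ with bounded energy, and $\varphi_k$ lies in the form domain. By \eqref{sturm}, it is an eigenfunction with eigenvalue $k^2$. This proves the second statement. \qed

\end{document}
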